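# Sharp Schauder and Lipschitz estimates for Stokes systems with touching interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stationary Stokes systems whose coefficients jump across finitely many interfaces, which may touch each other and the outer boundary. If the interfaces are $C^{k+1,\alpha}$ and the coefficients and data are piecewise $C^{k,\alpha}$, we prove that $(Du,p)$ is piecewise $C^{k,\alpha}$. This holds for every $k\ge0$ and $\alpha\in(0,1)$, uniformly in the distances between interfaces. The best exponents previously known were $\alpha/(1+\alpha)$ for $k=0$ and $\min\{\alpha,1/2\}$ for $k\ge1$. We also prove the Lipschitz estimate for piecewise Dini mean oscillation coefficients under a condition on the interfaces that is strictly weaker than $C^{1,\mathrm{Dini}}$. Both results are sharp and also hold for elliptic systems.

## 1. Introduction

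Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded domain. We study

$$\operatorname{div}(A\,Du)+\nabla p=\operatorname{div}f+b,\qquad \operatorname{div}u=g\quad\text{in }\Omega. \tag{1.1}$$

The divergence of a matrix is taken row by row. Each $A(x)$ is a linear map on $d\times d$ matrices, with

$$|A|\le\nu^{-1},\qquad AG:G\ge\nu|G|^2. \tag{1.2}$$

### 1.1 Previous results

Suppose the interfaces are $C^{k+1,\mu}$ and the coefficients and data are piecewise $C^{k,\delta}$. Piecewise $C^{k+1,\alpha}$ estimates for $u$ that are independent of the distances between interfaces are known with the following exponents.

| Authors | System | Order | Exponent $\alpha$ |
|---|---|---|---|
| Li–Vogelius [LV] | scalar | $k=0$ | $\min\{\delta,\frac{\mu}{d(1+\mu)}\}$ |
| Li–Nirenberg [LN] | elliptic | $k=0$ | $\min\{\delta,\frac{\mu}{2(1+\mu)}\}$ |
| Dong–Xu [DX1] | elliptic | $k=0$ | $\min\{\delta,\frac{\mu}{1+\mu}\}$ |
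| Choi–Dong–Xu [CDX] | Stokes | $k=0$ | $\min\{\delta,\frac{\mu}{1+\mu}\}$ |
| Kim [K] | elliptic | $k\ge1$ | $\min\{\delta,\mu,\frac14\}$ |
| Dong–Xu [DX2] | elliptic, parabolic | $k\ge1$ | $\min\{\mu,\frac12\}$, for $\delta>\frac12$ |
| Dong–Li–Xu [DLX] | Stokes | $k\ge1$ | $\min\{\delta,\mu,\frac12\}$ |

To my knowledge these are the best available results. We obtain $\alpha=\min\{\delta,\mu\}$ at every order. For elliptic systems this exponent was known with constants that may depend on the distances between interfaces; see [D].

The papers [DX1, CDX] also prove interior Lipschitz bounds for piecewise Dini mean oscillation coefficients and $C^{1,\mathrm{Dini}}$ interfaces.

### 1.2 Setting

Let $\Omega_1,\dots,\Omega_M$ be open subsets of $\Omega$, any two of which are nested or disjoint. Nothing is assumed about their closures. The *phases* are the nonempty sets

$$\Omega\cap\bigcap_{i\in I}\Omega_i\setminus\bigcup_{i\notin I}\overline{\Omega_i},\qquad I\subset\{1,\dots,M\}.$$

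A *modulus* is a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(r)/r^\beta$ is nonincreasing for some $\beta\in(0,1)$, and

$$\omega^*(r):=\int_0^r\frac{\omega(t)}t\,dt<\infty .$$

Then $\omega\le\omega^*$. Every bounded nondecreasing Dini function $\omega_0\not\equiv0$ is dominated by a modulus, namely $\beta\int_1^\infty\omega_0(rs)s^{-1-\beta}ds$.

Fix $R_0,K>0$. We consider open sets $O$ such that, for each $z\in\partial O$ and after a rigid motion taking $z$ to $0$,

$$O\cap B_{R_0}=\{x^d>h(x')\}\cap B_{R_0},$$

where $h$ is $K$-Lipschitz on $B'_{R_0}\subset\mathbb R^{d-1}$. We say that $\partial O$ is

- $C^{k+1,\alpha}$ if $\|h\|_{C^{k+1,\alpha}}\le K$;
- $C^{1,\omega}$ if $\nabla h$ has modulus of continuity $K\omega$;
- *$\omega$-flat* if, for every ball $B'_r(y')$ in the domain of $h$,

$$\inf_{\ell\text{ affine}}\ \sup_{B'_r(y')}|h-\ell|\le Kr\,\omega(r). \tag{1.3}$$

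We treat two cases. In the *interior case*, $\Omega'\Subset\Omega$. In the *global case*, $\Omega'=\Omega$ and $u=0$ on $\partial\Omega$.

We write $\phi\in PC^{k,\alpha}(\Omega')$ if, for each phase $D$, the function $\phi|_{D\cap\Omega'}$ extends to an element of $C^{k,\alpha}(\mathbb R^d)$. The norm is the largest of the corresponding quotient norms. For disjoint interfaces this is locally equivalent to the usual piecewise norm, uniformly in the distances (see Section 5, Step 3). The symbols $PC^{-1,\alpha}$ and $C^{-1,\alpha}$ mean $L^\infty$.

As in [CDX], piecewise mean oscillation is measured by

$$\|\phi\|_\omega=\|\phi\|_{L^\infty}+\sup_{B=B_r(x)}\frac1{r^d\omega(r)}\sum_D\int_{D\cap B}|\phi-(\phi)_{D\cap B}| .$$

The sum runs over the phases, and $(\phi)_E$ is the mean over $E$. The supremum runs over balls contained in $\Omega$ in the interior case, and over all balls in the global case.

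### 1.3 New results

In both theorems, $(u,p)\in W^{1,1}(\Omega)\times L^1(\Omega)$ is a distributional solution of (1.1).

**Theorem A.** *Let $k\ge0$ and $0<\alpha<1$. Let each $\partial\Omega_i$, and in the global case also $\partial\Omega$, be $C^{k+1,\alpha}$. If $\|A\|_{PC^{k,\alpha}(\Omega)}\le K$, then*

$$\|u\|_{PC^{k+1,\alpha}(\Omega')}+\|p\|_{PC^{k,\alpha}(\Omega')}\le C\big(\|u\|_{W^{1,1}}+\|p\|_{L^1}+\|(f,g)\|_{PC^{k,\alpha}}+\|b\|_{PC^{k-1,\alpha}}\big).$$

*The constant depends only on $d,\nu,M,R_0,K,k,\alpha$ and, in the interior case, $\operatorname{dist}(\Omega',\partial\Omega)$.*

**Theorem B.** *Let $\omega$ be a modulus. Let each $\partial\Omega_i$ be $\omega$-flat, and in the global case let $\partial\Omega$ be $C^{1,\omega}$. Suppose $\|A\|_\omega\le K$ and $b=0$. Put $U=(Du,p)$, $\mathcal F=(f,g)$ and $N=\|U\|_{L^1(\Omega)}+\|\mathcal F\|_\omega$. Then $\|U\|_{L^\infty(\Omega')}\le CN$. For almost all $x,y\in\Omega'$ in the same phase,*

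$$|U(x)-U(y)|\le CN\big(\omega^*(|x-y|)+|A(x)-A(y)|\big)+C|\mathcal F(x)-\mathcal F(y)|. \tag{1.4}$$

*The constant depends only on $d,\nu,M,R_0,K,\omega$ and, in the interior case, $\operatorname{dist}(\Omega',\partial\Omega)$.*

The increments of $A$ and $\mathcal F$ also appear in the estimate of [CDX]. When the interfaces are disjoint, as in the main theorem there, Campanato's argument shows that $A$ and $\mathcal F$ have modulus of continuity $O(\omega^*)$ on each phase within $\Omega'$. By (1.4), so does $U$. Thus Theorem B contains the main theorem of [CDX]. In its Hölder part, $C^{1,\gamma_0/(1-\gamma_0)}$ interfaces are replaced by $C^{1,\gamma_0}$ interfaces.

Section 7 shows that the exponent in Theorem A is optimal, that (1.3) is strictly weaker than $C^{1,\mathrm{Dini}}$, and that the Dini condition in (1.3) cannot be relaxed.

The theorems have three further consequences.

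1. **Elliptic systems.** Both theorems hold for $\operatorname{div}(ADu)=\operatorname{div}f+b$ with $u:\Omega\to\mathbb R^n$, $n\ge1$. Delete $p$, $g$ and the matrix $J$ from the proofs below. This improves the elliptic results in the table.
2. **Symmetric gradients.** It suffices to assume $AG:G\ge\nu|\operatorname{sym}G|^2$. Adding $\frac\nu2((\operatorname{tr}G)I-G^T)$ to $AG$ leaves (1.1) unchanged and gives (1.2) with a new constant.
3. **Navier–Stokes.** Let $b=-(u\cdot\nabla)u$, and assume the other hypotheses of Theorem A. Our interior proof is local, so it can be applied at orders $0,1,\dots,k$ on shrinking domains. Hence every solution with $u$ locally Lipschitz lies in $PC^{k+1,\alpha}(\Omega')\times PC^{k,\alpha}(\Omega')$. For disjoint interfaces, [CDX] shows that $u$ is locally Lipschitz whenever $(u,p)\in W^{1,q}\times L^q$ with $q>1$ and $q\ge d/2$.

### 1.4 Method

The exponent $\alpha/(1+\alpha)$ arises when nearby interfaces are replaced by *parallel* planes. We give each interface its own slope. The resulting piecewise constant *profiles* solve the system at scale $r$ up to an error $O(r^\alpha)$. Parallel planes are used only for the difference between the solution and a profile, where no rate is needed.

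For higher derivatives we differentiate in constant directions. The resulting jumps carry a small factor and can be absorbed. This avoids the $C^{1/2}$ vector fields of [DX2, DLX].

Several ingredients come from earlier work:

- Comparison with laminates goes back to [CKV, LV, LN].
- The summation of Dini errors follows [DK].
- The duality treatment of $W^{1,1}$ solutions follows [B].
- Corrections of jumps by Heaviside terms appear in [DX2, K].
- The piecewise Hölder bounds for even singular integrals in [MOV] suggested that no loss should occur.

## 2. Preliminaries

Write $x=(x',x^d)$, and let $D'$ denote the derivatives in $x'$. A *state* is an element $(G,p)$ of $\mathbb R^{d\times d}\times\mathbb R$.

To allow flattening and reflection at $\partial\Omega$, we generalize the system slightly. Let $J_+=I$ and $J_-=\operatorname{diag}(-1,\dots,-1,1)$. Let $\mathbb K_\pm$ be the set of maps

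$$\mathcal A(G,p)=(AG+pJ,\ J:G),\qquad A\text{ satisfying (1.2)},\quad |J-J_\pm|\le\delta_0 .$$

These sets are compact, convex and closed under transposition. We fix $\delta_0=\delta_0(d)$ so small that this section remains valid with $2\delta_0$ in place of $\delta_0$.

A measurable $\mathcal A(x)$ is *admissible* if, for some $\lambda\in[-\infty,\infty]$, it lies in $\mathbb K_+$ for $x^d>\lambda$ and in $\mathbb K_-$ for $x^d<\lambda$. An admissible coefficient on a ball is extended admissibly to $\mathbb R^d$ when needed.

We say that $U=(Du,p)\in L^2_{\rm loc}$ *solves* $(\mathcal A,\mathcal F)$, where $\mathcal F=(f,g)$, if

$$\mathcal AU-\mathcal F=(\sigma,0),\qquad\operatorname{div}\sigma=0 .$$

For $J=I$ this is (1.1) with $b=0$.

We use the weak norm

$$\|U\|_{x,r}=\sup\Big\{r^{-d}\Big|\int U\cdot\phi\Big|:\ \phi\in C_c^\infty(B_r(x)),\ r|D\phi|\le1\Big\},\qquad\|U\|_*=\|U\|_{0,1}.$$

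It satisfies

$$\|U\|_{x,r}\le r^{-d}\|U\|_{L^1(B_r(x))},\qquad \|U\|_{y,s}\le(r/s)^{d+1}\|U\|_{x,r}\ \text{ if }B_s(y)\subset B_r(x). \tag{2.1}$$

At Lebesgue points, $|U(x)|\le C\liminf_{r\to0}\|U\|_{x,r}$. By Arzelà–Ascoli, weak convergence in $L^2(B_r(x))$ implies convergence in $\|\cdot\|_{x,r}$. Both this norm and the notion of solution are compatible with the rescaling $U\mapsto U(x+r\,\cdot)$.

The following absorption lemma is standard; see [S].

**Lemma 2.1.** *Let $q\in\{2,\infty\}$, $\mu\ge0$, and $U\in L^q(B)$ for a ball $B$. There is $\tau=\tau(d,\mu)>0$ with the following property. If*

$$\rho^\mu\|U\|_{L^q(B_{\rho/2}(y))}\le\tau\rho^\mu\|U\|_{L^q(B_\rho(y))}+H\quad\text{for all }B_\rho(y)\subset B,$$

*then the left side is at most $C(d,\mu)H$ for all these balls.*

*Proof.* Let $Q<\infty$ be the supremum of the left side. Cover $B_{\rho/2}(y)$ by $C(d)$ balls $B_{\rho/8}(z)$ centred in it, and apply the hypothesis to each $B_{\rho/4}(z)$. Since $B_{\rho/2}(z)\subset B$, this gives $Q\le C(\tau Q+H)$. ∎

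Let $\mathcal H$ be the closure in $L^2(\mathbb R^d)$ of $\{(D\phi,\psi):\phi,\psi\in C_c^\infty\}$.

**Lemma 2.2.** *Let $\mathcal A$ be admissible.*

*(a) For each $\mathcal F\in L^2(\mathbb R^d)$ there is a unique $U\in\mathcal H$ solving $(\mathcal A,\mathcal F)$, and $\|U\|_{L^2}\le C\|\mathcal F\|_{L^2}$.*

*(b) If $U$ solves $(\mathcal A,\mathcal F)$ in $B_1$ and $s<1$, then $\|U\|_{L^2(B_s)}\le C_s(\|U\|_*+\|\mathcal F\|_{L^2(B_1)})$.*

*(c) Let $U\in L^2(B)$ solve $(\mathcal A,\mathcal F)$ in a ball $B$. Let $\mathcal A^t$ be admissible, with $\mathcal A^t\to\mathcal A$ in $L^1(B)$, and let $\mathcal F^t\to\mathcal F$ in $L^2(B)$. Then there are solutions $U^t$ of $(\mathcal A^t,\mathcal F^t)$ in $B$ with $U^t\to U$ in $L^2(B)$.*

*Proof.* (a) Let $J_0=J_\pm$ on $\{\pm(x^d-\lambda)>0\}$. Consider test functions $q$ supported off $\{x^d=\lambda\}$ with integral zero on each side. They are dense in $L^2(\mathbb R^d)$.

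For such $q$, solve the divergence equation with zero boundary values in a large half-ball on each side, or in a large ball if $\lambda=\pm\infty$ (Bogovskii's theorem). On the lower side, change the sign of the first $d-1$ components. This gives $\phi$ with $J_0:D\phi=q$ and $\|D\phi\|_2\le C_d\|q\|_2$. Hence, for small $\delta_0$,

$$\|q\|_2\le C_d\sup\Big\{\int qJ:D\phi\ :\ \phi\in C_c^\infty,\ \|D\phi\|_2\le1\Big\}\qquad\text{for all }q\in L^2(\mathbb R^d). \tag{2.2}$$

Coercivity (1.2) and the inf-sup condition (2.2) give (a), by the Babuška–Brezzi theorem.

(b) First let $U\in L^2(B_1)$ and $(u)_{B_1}=0$. Unlabelled norms are in $L^2(B_1)$. Testing with $\psi^2u$, for a cutoff $\psi$, gives

$$\|Du\|_{L^2(B_{3/4})}^2\le C(\|U\|+\|\mathcal F\|)(\|u\|+\|\mathcal F\|).$$

By Rellich's theorem, $\|u\|\le\tau\|U\|+C_\tau\|U\|_*$ for every $\tau>0$.

For the pressure, take $\psi\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$. For $\phi$ as in (2.2), put $\phi_0=\phi-(\phi)_{B_1}$. Then

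$$\int\psi pJ:D\phi=-\int(ADu-f):D(\psi\phi_0)-\int pJ:(\phi_0\otimes\nabla\psi).$$

As $\phi$ and $\lambda$ vary, the functions $J_0:(\phi_0\otimes\nabla\psi)$ form a precompact subset of $L^2(B_1)$. Approximating this set by finitely many test functions bounds the last integral by $(\tau+C_d\delta_0)\|p\|+C_\tau\|U\|_*$.

Combining these bounds with (2.2), we obtain for every $\tau>0$

$$\|U\|_{L^2(B_{1/2})}\le(\tau+C_d\delta_0)\|U\|+C_\tau(\|U\|_*+\|\mathcal F\|).$$

Rescale this to all balls contained in $B_{(1+s)/2}$. Then (2.1), Lemma 2.1 with $\mu=d/2+1$, and a covering give (b).

(c) Add to $U$ the solution from (a) with coefficient $\mathcal A^t$ and data $\chi_B[(\mathcal A-\mathcal A^t)U+\mathcal F^t-\mathcal F]$. These data tend to $0$ in $L^2$. ∎

If $V,Z\in\mathcal H$ solve $(\mathcal A,R)$ and $(\mathcal A^T,\phi)$ respectively, with $L^2$ data, then

$$\int V\cdot\phi=\int\mathcal AV\cdot Z=\int R\cdot Z. \tag{2.3}$$

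### Cauchy data

For a slope $a\in\mathbb R^{d-1}$ with $|a|\le1$, put $n_a=(-a,1)$ and $t_i=e_i+a^ie_d$ for $i<d$. Fix $\mathcal A\in\mathbb K_\pm$ and $\mathcal F=(f,g)$.

A state $P=(G,p)$ is *compatible* if $J:G=g$. Its stress is $\sigma=AG+pJ-f$. Its *Cauchy data for the slope $a$* are

$$\xi=(Gt_1,\dots,Gt_{d-1},\sigma n_a).$$

**Lemma 2.3.** *Each $\xi$ is the Cauchy data of exactly one compatible state,*

$$P=S(\mathcal A,a)(\xi,\mathcal F).$$

*The map $S(\mathcal A,a)$ is linear and depends smoothly on $(\mathcal A,a)$, with bounded derivatives of all orders.*

*Proof.* By compactness and a dimension count, it suffices to show that $\xi=0$ and $\mathcal F=0$ force $P=0$. In that case $G=c\otimes n_a$ with $c\cdot Jn_a=0$. Hence $0=c\cdot\sigma n_a=AG:G$, so $G=0$. Then $pJn_a=0$, so $p=0$. ∎

Suppose $\mathcal AU-\mathcal F=(\sigma,0)$ and $\operatorname{div}\sigma=b$. Then $\xi^0=(D'u,\sigma e_d)$ satisfies

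$$U=S(\mathcal A,0)(\xi^0,\mathcal F),\qquad\partial_d\xi^0=\Big(D'\partial_du,\ b-\sum_{i<d}\partial_i\sigma\,e_i\Big). \tag{2.4}$$

**Lemma 2.4 (laminates).** *Let $\mathcal A=\mathcal A(x^d)$ be admissible, and let $U$ solve $(\mathcal A,0)$ in $B_1$. Then $\|\xi^0\|_{C^{0,1}(B_{1/2})}\le C(d,\nu)\|U\|_*$.*

*Proof.* Difference quotients and Lemma 2.2(b) bound each $(D')^lU$ in $L^2(B_{3/4})$. By (2.4), each $(D')^l\xi^0$ and $\partial_d(D')^l\xi^0$ is bounded in the same space. Sobolev embedding in $x^d$ and then in $x'$ bounds $\xi^0$ and $D'\xi^0$ pointwise on $B_{1/2}$. Now (2.4) bounds $D'U$, and hence $\partial_d\xi^0$. ∎

## 3. Profiles

A *layering* consists of Lipschitz functions $h_1\le\dots\le h_m$ on $\mathbb R^{d-1}$, $m\ge1$, and an index $j_*\in\{0,\dots,m\}$ such that $h_{j_*}$ is constant. Here $h_0=-\infty$ and $h_{m+1}=+\infty$, so $j_*=0$ is always allowed. The layers

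$$D_j=\{h_j(x')<x^d<h_{j+1}(x')\},\qquad 0\le j\le m,$$

may be empty.

Put $\mathbb K_j=\mathbb K_+$ for $j\ge j_*$ and $\mathbb K_j=\mathbb K_-$ for $j<j_*$. A coefficient is *adapted* if it takes values in $\mathbb K_j$ on $D_j$. Adapted coefficients are admissible.

Write $\chi_j=\chi_{\{x^d>h_j(x')\}}$ and $n_j=(-\nabla h_j(x'),1)$. Then, in distributions,

$$\nabla\chi_j=\partial_d(\chi_jn_j). \tag{3.1}$$

*Frozen data* consist of slopes $a_1,\dots,a_m$ and, for $0\le j\le m$, constants $\mathcal A_j\in\mathbb K_j$ and $\mathcal F_j$ with $|\mathcal F_j|\le1$.

A *profile* for these data is a tuple of states $P=(P_0,\dots,P_m)$ such that

- $P_j$ is compatible with $(\mathcal A_j,\mathcal F_j)$ for $0\le j\le m$;
- $P_{j-1}$ and $P_j$ have the same Cauchy data $\xi_j$ for the slope $a_j$, for $1\le j\le m$.

We put $|P|=\max_j|P_j|$, and identify $P$ with the function equal to $P_j$ on $D_j$.

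By Lemma 2.3, any one $\xi_j$ can be prescribed freely and determines the profile. Moreover $1+|P|$ and $1+|\xi_j|$ are comparable. The difference of two profiles is a *homogeneous* profile, meaning one with all $\mathcal F_j=0$.

**Lemma 3.1.** *Let $0<\gamma<1$. There are $\theta\in(0,\frac12)$, $\varepsilon_0\in(0,\frac18)$ and $C$, depending only on $d,m,\nu,\gamma$, such that the following holds whenever $|\nabla h_j|,|a_j|\le\varepsilon_0$ for all $j$.*

*(a) For every ball $B_r(x)$, homogeneous profiles satisfy $|Q|\le C\|Q\|_{x,r}$. Consequently all profiles satisfy $|P|\le C(1+\|P\|_{x,r})$.*

*(b) Let $\mathcal A$ be adapted, and let $U$ solve $(\mathcal A,\mathcal F)$ in $B_r(x)$. Suppose that, for some $\eta\le\varepsilon_0$ and all $j$,*

$$|\nabla h_j-a_j|\le\eta\ \text{ on }B'_r(x'),\qquad|\mathcal A-\mathcal A_j|,\ |\mathcal F-\mathcal F_j|\le\eta\ \text{ on }D_j\cap B_r(x).$$

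*Then for each profile $P$ there is a profile $P'$ with*

$$\|U-P'\|_{x,\theta r}\le\theta^\gamma\|U-P\|_{x,r}+C\eta(1+|P|). \tag{3.2}$$

*Proof.* Rescale so that $B_r(x)=B_1$. Both parts use a sequence of configurations with $\varepsilon_0\to0$. Along a subsequence, $j_*$ is fixed, $\mathcal A_j\to\bar{\mathcal A}_j$, and each $h_j$ converges on $B_1'$ to a constant in $[-\infty,\infty]$. The layers then converge in measure in $B_1$ to flat layers. For a profile of the limiting data all slopes vanish, so all the $\xi_j$ coincide.

(a) If the claim fails, we obtain a limiting homogeneous profile $\bar Q$ with $|\bar Q|=1$ that vanishes a.e. in $B_1$. Some limiting layer has positive measure in $B_1$, so its state is zero. Then all Cauchy data vanish and $\bar Q=0$, a contradiction.

(b) *Step 1: profiles are approximate solutions.* Let $P_j=(G_j,p_j)$ have stress $\sigma_j$. The matching conditions say that

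$$G_j-G_{j-1}=c_j\otimes n_{a_j},\qquad T_jn_{a_j}=0,\quad\text{where }T_j=\sigma_j-\sigma_{j-1}.$$

Define

$$\hat u=G_0x+\sum_jc_j\,(x^d-h_j(x'))_+,\qquad\hat\sigma=\sigma_0+\sum_j\chi_j\big(T_j-(T_jn_j)\otimes e_d\big),$$

and let $\hat P=(D\hat u,p_j)$ on $D_j$. By (3.1), $\operatorname{div}\hat\sigma=0$. Since $|n_j-n_{a_j}|\le\eta$, we have on $D_j\cap B_1$

$$|\hat P-P_j|+|\hat\sigma-\sigma_j|\le C\eta(1+|P|).$$

Therefore $W=U-\hat P$ solves $(\mathcal A,R)$, where

$$R=\mathcal F-\mathcal A\hat P+(\hat\sigma,0),\qquad |R|\le C\eta(1+|P|).$$

The differences $a_i-a_j$ do not enter this bound.

*Step 2: compactness.* We claim that, for suitable $\theta$ and $\varepsilon_0$, the following holds. If $W$ solves $(\mathcal A,R)$ in $B_1$ with $\|W\|_*\le1$ and $|R|\le\varepsilon_0$, then some homogeneous profile $Q$ satisfies $\|W-Q\|_{0,\theta}\le\theta^\gamma$.

Suppose this fails for a fixed $\theta$ along a sequence $\varepsilon_0\to0$. Along a subsequence, $\mathcal A$ converges boundedly and in measure to an admissible laminate $\bar{\mathcal A}(x^d)$. By Lemma 2.2(b), we may also assume $W\rightharpoonup\bar W$ in $L^2_{\rm loc}(B_1)$. Then $\bar W$ solves $(\bar{\mathcal A},0)$ and $\|\bar W\|_*\le1$.

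Let $\bar\xi$ be the value at $0$ of the function $\xi^0$ associated with $\bar W$. Let $\bar Q$ be the limiting homogeneous profile with Cauchy data $\bar\xi$. Lemma 2.4 and (2.4) give

$$\|\bar W-\bar Q\|_{0,\theta}\le C_1(d,\nu)\,\theta.$$

Along the sequence, let $Q$ be the homogeneous profile with $\xi_1=\bar\xi$. By Lemma 2.3, $Q\to\bar Q$ in $L^1(B_1)$. Hence $\limsup\|W-Q\|_{0,\theta}\le C_1\theta$. If $\theta$ is chosen with $C_1\theta<\theta^\gamma$, this is a contradiction.

*Step 3.* Take $W$ and $R$ from Step 1, and put $L=\|W\|_*+\varepsilon_0^{-1}\|R\|_\infty$. We may assume $0<L<\infty$. Apply Step 2 to $W/L$ and set $P'=P+LQ$. ∎

We first deduce a Lipschitz bound for regular problems. These will serve as comparison problems in Section 4.

**Lemma 3.2.** *Suppose $|\nabla h_j|\le\varepsilon_0$. Suppose that on $D_j\cap B_1$ the functions $\mathcal A,\mathcal F$ agree with functions $\mathcal A_j:B_1\to\mathbb K_j$ and $\mathcal F_j$, where $|\mathcal F_j|\le1$. Let $\nabla h_j$, $\mathcal A_j$ and $\mathcal F_j$ be $\Lambda$-Lipschitz. Then every solution of $(\mathcal A,\mathcal F)$ in $B_1$ satisfies*

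$$\|U\|_{L^\infty(B_{1/2})}\le C_\Lambda(1+\|U\|_*).$$

*Proof.* Freeze all data at a Lebesgue point $x\in B_{1/2}$. Let $r_n=\theta^nr_0$, with $r_0$ small. Start from a profile $P^0$ with $|P^0|\le C$, and apply (3.2) repeatedly. We get profiles $P^n$ such that $e_n=\|U-P^n\|_{x,r_n}$ satisfies

$$e_{n+1}\le\theta^\gamma e_n+C\Lambda r_n(1+|P^n|).$$

By Lemma 3.1(a), $|P^{n+1}-P^n|\le C(e_n+e_{n+1})$. Summing, $M_n=1+\max_{i\le n}|P^i|$ satisfies

$$M_n+\sum_{i\le n}e_i\le C(1+e_0)+C\Lambda r_0M_n.$$

Choose $r_0$ so that the last term is absorbed. Then $\|U\|_{x,r_n}\le C_\Lambda(1+\|U\|_*)$ for all $n$. Let $n\to\infty$. ∎

## 4. The local Dini estimate

Fix a modulus $\omega$, and take $\gamma=(1+\beta)/2$ in Lemma 3.1. In this section $\|\cdot\|_\omega$ refers to the layers $D_j$ and to balls contained in $B_1$. Constants depend only on $d,m,\nu,K,\omega$.

**Proposition 4.1.** *Suppose $|\nabla h_j|\le\varepsilon_0$ and each $h_j$ satisfies (1.3) in $B_1'$. Let $\mathcal A$ be adapted, with $\|\mathcal A\|_\omega\le K$, and let $\|\mathcal F\|_\omega\le1$. Let $U$ solve $(\mathcal A,\mathcal F)$ in $B_1$, and put $N=1+\|U\|_*$. Then*

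$$\|U\|_{L^\infty(B_{1/2})}\le CN. \tag{4.1}$$

*For almost all $x,y\in D_j\cap B_{1/4}$,*

$$|U(x)-U(y)|\le CN\big(\omega^*(|x-y|)+|\mathcal A(x)-\mathcal A(y)|\big)+C|\mathcal F(x)-\mathcal F(y)|. \tag{4.2}$$

*The same holds for distributional solutions $U\in L^1(B_1)$.*

### 4.1 Frozen data at each scale

Let $\zeta$ be an even nonnegative mollifier supported in $B_1'$, and put $h_j^r=h_j*\zeta_r$. These functions again form a layering with slopes at most $\varepsilon_0$. Call its layers $D_j^r$.

Mollification preserves affine functions. So if $B'_{4r}(x')\subset B_1'$ and $\theta r\le s\le r$, then (1.3) gives

$$r^{-1}|h_j^r-h_j|+r|D^2h_j^r|+|\nabla h_j^s-\nabla h_j^r(x')|\le C\omega(r)\quad\text{on }B'_{3r}(x'). \tag{4.3}$$

Summing over scales shows that $\nabla h_j^r\to\nabla h_j$ locally uniformly in $B_1'$. It also shows that $\nabla h_j$ has modulus of continuity $C\omega^*$ on $B'_{1/2}$. These facts do not require small slopes.

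For $B_{4r}(x)\subset B_1$, define the *frozen data at $(x,r)$* by

$$a_j=\nabla h_j^r(x'),\qquad(\mathcal A_j,\mathcal F_j)=\text{the mean of }(\mathcal A,\mathcal F)\text{ over }D_j\cap B_{4r}(x).$$

If that set is empty, take any $\mathcal A_j\in\mathbb K_j$ and $\mathcal F_j=0$. Profiles for these data are called $(x,r)$-profiles. We regard them as functions on the true layers $D_j$.

The *model at $(x,r)$* is the pair $(\mathcal A^\circ,\mathcal F^\circ)$ equal to $(\mathcal A_j,\mathcal F_j)$ on $D_j^r$. By (4.3) and the hypotheses,

$$\int_{B_r(x)}|\mathcal A^\circ-\mathcal A|+|\mathcal F^\circ-\mathcal F|\le Cr^d\omega(r). \tag{4.4}$$

In a thin layer, the frozen constants may change by a large amount from one scale to the next. This is harmless, because the two faces of a thin layer are nearly parallel. The next lemma makes this precise.

For $x\in D_j$ put $\kappa(x)=\max\{j,1\}$. This is the index of an interface bounding $D_j$.

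**Lemma 4.2.** *Let $B_{4r}(x)\subset B_1$, $B_s(y)\subset B_r(x)$, $s\ge\theta r$, $y\in D_j$ and $\kappa=\kappa(y)$. Let $P$ be an $(x,r)$-profile, and let $\tilde P$ be the $(y,s)$-profile with $\tilde\xi_\kappa=\xi_\kappa$. Then*

$$\int_{B_s(y)}|P-\tilde P|\le Cs^d\omega(r)(1+|P|).$$

*Proof.* Tildes denote the data at $(y,s)$. Write $\omega=\omega(r)$ and put

$$L=1+|P|,\qquad v_i=s^{-d}|D_i\cap B_{4s}(y)|,\qquad\Delta_i=|\mathcal A_i-\tilde{\mathcal A}_i|+|\mathcal F_i-\tilde{\mathcal F}_i|.$$

We have $|\tilde P|\le CL$. Since $B_{4s}(y)\subset B_{4r}(x)$, the hypotheses and (4.3) give

$$v_i\Delta_i\le C\omega,\qquad|a_i-\tilde a_i|\le C\omega. \tag{4.5}$$

Let $I$ be the set of $i$ such that $\{h_i(z')\le z^d\le h_{i+1}(z')\}$ meets $B_s(y)$. Since the ball is connected, $I$ is an interval of integers, and it contains $j$. We claim that

$$|\tilde a_{i+1}-\tilde a_i|\le Cv_i\qquad\text{for }i\in I,\ 1\le i\le m-1. \tag{4.6}$$

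Let $T=h_{i+1}-h_i\ge0$. On $B'_s(y')$ we have $h_i<y^d+2s$ and $h_{i+1}>y^d-2s$. Hence

$$v_i\ge s^{-d}\int_{B'_s(y')}\min\{T,s\}.$$

The oscillation of $T$ on $B_s'(y')$ is at most $s/2$. So either $T\ge s/2$ throughout this ball or $T\le s$ throughout it. In the first case $v_i\ge c(d)$, and (4.6) is trivial. In the second,

$$|\tilde a_{i+1}-\tilde a_i|=|(T*\nabla\zeta_s)(y')|\le Cs^{-d}\int_{B'_s(y')}T\le Cv_i.$$

This proves (4.6).

Put $\epsilon_l=\xi_l-\tilde\xi_l$. If $l\in\{i,i+1\}$ and $1\le l\le m$, Lemma 2.3 gives

$$|P_i-\tilde P_i|+|\sigma_i-\tilde\sigma_i|\le C|\epsilon_l|+C(\Delta_i+\omega)L. \tag{4.7}$$

The difference $\xi_{i+1}-\xi_i$ is a fixed bilinear function of $a_{i+1}-a_i$ and $(G_i,\sigma_i)$. So for $i$ as in (4.6) and either choice of $l$, the bounds (4.5)–(4.7) give

$$|\epsilon_{i+1}-\epsilon_i|\le C\omega L+Cv_i\big(|\epsilon_l|+(\Delta_i+\omega)L\big)\le C\omega L+C|\epsilon_l|.$$

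Start from $\epsilon_\kappa=0$ and move up and down through $I$. This gives $|\epsilon_l|\le C\omega L$ for every interface bounding a layer with index in $I$. By (4.5) and (4.7), $v_i|P_i-\tilde P_i|\le C\omega L$ for $i\in I$. Summing over $i$ proves the lemma. ∎

### 4.2 Decay of the excess

For a function $U$ and a point $x$ in one of the layers, define

$$E(x,r)=\min\{\|U-P\|_{x,r}:P\text{ is an }(x,r)\text{-profile}\}.$$

By Lemma 3.1(a), a minimizer $P^{x,r}$ exists, and

$$E(x,r)+|P^{x,r}|\le C(1+\|U\|_{x,r}). \tag{4.8}$$

Let $\xi(x,r)$ denote the Cauchy data $\xi_{\kappa(x)}$ of $P^{x,r}$.

**Lemma 4.3.** *There is $r_*\in(0,\frac1{32})$ with the following property. Let $r\le r_*$, $x\in D_j$ and $B_{4r}(x)\subset B_1$. Suppose $L=1+\|U\|_{L^\infty(B_r(x))}<\infty$.*

*(a) Suppose $U$ solves $(\mathcal A',\mathcal F')$ in $B_r(x)$, where $\mathcal A',\mathcal F'$ are bounded and*

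$$\int_{B_r(x)}|\mathcal A'-\mathcal A|+|\mathcal F'-\mathcal F|\le K'r^d\omega(r).$$

*Then $E(x,\theta r)\le\theta^\gamma E(x,r)+C\omega(r)L$, with $C$ depending also on $K'$.*

*(b) If $y\in D_j$, $B_s(y)\subset B_r(x)$ and $s\ge\theta r$, then*

$$|\xi(x,r)-\xi(y,s)|\le C\big(E(x,r)+\omega(r)L\big).$$

*Proof.* (a) Let $(\mathcal A^\circ,\mathcal F^\circ)$ be the model at $(x,r)$, and put

$$R=\chi_{B_r(x)}\big[(\mathcal A^\circ-\mathcal A')U+\mathcal F'-\mathcal F^\circ\big].$$

By (4.4), $\|R\|_{L^1}\le Cr^d\omega(r)L$. Let $V\in\mathcal H$ solve $(\mathcal A^\circ,R)$. Then $U-V$ solves the model problem in $B_r(x)$.

Let $\phi$ be a test function in the definition of $\|\cdot\|_{x,r}$, and let $Z\in\mathcal H$ solve $((\mathcal A^\circ)^T,\phi)$. Lemma 2.2(a) gives $\|Z\|_{x,2r}\le C$. Since $r|D^2h_i^r|\le C$, Lemma 3.2 applies on $B_{2r}(x)$ and gives $|Z|\le C$ on $B_r(x)$. By (2.3),

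$$\|V\|_{x,r}\le C\omega(r)L.$$

Apply Lemma 3.1(b) to $U-V$ and $P^{x,r}$ on the layers $D_i^r$, with $\eta=C\omega(r)$. We have $\eta\le\varepsilon_0$ if $r_*$ is small. The resulting profile $P'$ satisfies $|P'|\le CL$, by Lemma 3.1(a).

By (4.3), moving either profile from the layers $D_i^r$ to the layers $D_i$ changes it by at most $Cr^d\omega(r)L$ in $L^1(B_r(x))$. Hence

$$\|U-P'\|_{x,\theta r}\le\theta^\gamma E(x,r)+C\omega(r)L.$$

Lemma 4.2 replaces $P'$ by an $(x,\theta r)$-profile at the cost of another $C\omega(r)L$.

(b) Let $\tilde P$ be obtained from $P^{x,r}$ by Lemma 4.2. Then

$$\|U-P^{y,s}\|_{y,s}\le\|U-\tilde P\|_{y,s}\le C\big(E(x,r)+\omega(r)L\big).$$

Apply Lemma 3.1(a) to $\tilde P-P^{y,s}$. ∎

### 4.3 Proof of Proposition 4.1

*Step 1: regularization.* Let $t>0$ be small. Take a partition of unity $\psi_l$ on $B_{7/8}$, with $|\nabla\psi_l|\le C/t$, subordinate to boundedly overlapping balls $B_t(z_l)$ centred in $B_{7/8}$. Put

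$$(\mathcal A^t,\mathcal F^t)=\sum_l\psi_l\cdot\big(\text{the model at }(z_l,t)\big).$$

All these models have the same layers $D_j^t$. By convexity of $\mathbb K_j$, Lemma 3.2 applies to $(\mathcal A^t,\mathcal F^t)$, with $\Lambda\le C$, after rescaling any ball in $B_{7/8}$ of radius at most $t$. By (4.4),

$$\int_{B_r(x)}|\mathcal A^t-\mathcal A|+|\mathcal F^t-\mathcal F|\le Cr^d\omega(t)\qquad\text{for }r\ge t,\ B_r(x)\subset B_{7/8}. \tag{4.9}$$

Lemma 2.2(c) gives solutions $U^t$ of $(\mathcal A^t,\mathcal F^t)$ with $U^t\to U$ in $L^2(B_{7/8})$. They are locally bounded, by Lemma 3.2.

*Step 2: proof of (4.1).* We claim that for a.e. $x\in B_{3/4}$ and all $r\le r_*$,

$$|U^t(x)|\le C(1+\|U^t\|_{x,r})+C\omega^*(r)\|U^t\|_{L^\infty(B_r(x))}. \tag{4.10}$$

For $r\le t$ this follows from Lemma 3.2.

For $r>t$, let $r_i=\theta^ir$, and let $n$ be the last index with $r_n\ge t$. Define $E$ and $\xi$ using the function $U^t$ and the frozen data of $(\mathcal A,\mathcal F)$. Put $L=1+\|U^t\|_{L^\infty(B_r(x))}$. By (4.9), Lemma 4.3 applies at each scale $r_i$ with $i\le n$. Summing both parts and using (4.8) gives

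$$\sum_{i\le n}E(x,r_i)+|\xi(x,r_n)|\le C(1+\|U^t\|_{x,r})+C\omega^*(r)L.$$

Lemma 3.2 and (2.1) give

$$|U^t(x)|\le C(1+\|U^t\|_{x,t})\le C\big(1+E(x,r_n)+|\xi(x,r_n)|\big).$$

This proves (4.10).

For $B_\rho(y)\subset B_{3/4}$, apply (4.10) at points $x\in B_{\rho/2}(y)$ with $r=c\rho$, where $c$ is a small constant. By (2.1), the hypothesis of Lemma 2.1 holds with $q=\infty$, $\mu=d+1$ and $H=C(1+\|U^t\|_{0,3/4})$. Therefore $\|U^t\|_{L^\infty(B_{1/2})}\le CH$. Letting $t\to0$ proves (4.1).

*Step 3: proof of (4.2).* Now define $E$ and $\xi$ using $U$ itself. Let $x\in D_j\cap B_{1/4}$ and $r\le r_*$. Iterate Lemma 4.3(a) from a radius in $(\theta r_*,r_*]$ down to $r$. Since $\omega(\theta^{-i}r)\le\theta^{-i\beta}\omega(r)$ and $\gamma>\beta$, we get

$$E(x,r)\le CN\omega(r).$$

Let $\kappa=\kappa(x)$. Let $\xi(x)$ be the Cauchy data of $U(x)$ for the slope $\nabla h_\kappa(x')$, computed with $\mathcal A(x)$ and $\mathcal F(x)$.

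Suppose $x$ is a Lebesgue point of $U$, $\mathcal A$ and $\mathcal F$. Small balls around $x$ lie in $D_j$. So, as $r\to0$, the $j$th frozen constants tend to $\mathcal A(x)$ and $\mathcal F(x)$, and $P_j^{x,r}\to U(x)$. Hence $\xi(x,r)\to\xi(x)$. Summing Lemma 4.3(b) over scales gives

$$|\xi(x)-\xi(x,r)|\le CN\omega^*(r).$$

Let $y\in D_j\cap B_{1/4}$ be another such point, with $s=|x-y|\le r_*/2$. Lemma 4.3(b) gives $|\xi(x,2s)-\xi(y,s)|\le CN\omega(s)$. Therefore

$$|\xi(x)-\xi(y)|\le CN\omega^*(s).$$

On $D_j$ we have $U=S(\mathcal A,\nabla h_\kappa)(\xi,\mathcal F)$, so (4.2) follows from Lemma 2.3. For $s>r_*/2$ it follows from (4.1).

*Step 4: solutions in $L^1$.* Let $U_n$ and $\Sigma_n$ be mollifications of $U$ and $\mathcal AU-\mathcal F$. Put

$$R_n=\chi_{B_{1/2}}(\mathcal AU_n-\mathcal F-\Sigma_n).$$

Each $R_n$ is bounded, and $R_n\to0$ in $L^1$. Let $V_n\in\mathcal H$ solve $(\mathcal A,R_n)$. Then $U_n-V_n$ is an $L^2$ solution of $(\mathcal A,\mathcal F)$ in $B_{1/2}$.

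Test functions $\phi$ for $\|\cdot\|_*$ satisfy $\|\phi\|_\omega\le C$. Applying (4.1) to $(\mathcal A^T,\phi)$ and using (2.3) gives $\|V_n\|_*\le C\|R_n\|_{L^1}\to0$.

Thus $U_n-V_n\to U$ in distributions, and by (4.1) this sequence is bounded in $L^\infty(B_{1/4})$. So $U$ is bounded on $B_{1/4}$. The same argument applies in every ball contained in $B_1$. Hence $U\in L^\infty_{\rm loc}(B_1)$, and Steps 1–3 apply. ∎

## 5. The local Schauder estimate

We take the $C^{k,\alpha}$ norm to be the sum of the $C^\alpha$ norms of all derivatives of order at most $k$. Put $\rho_k=2^{-k-2}$.

**Proposition 5.1.** *Given $k\ge0$, $\alpha\in(0,1)$ and $\Lambda$, there are $\varepsilon>0$ and $C$, depending also on $d,m,\nu$, with the following property.*

*Suppose $\|\nabla h_j\|_{C^{k,\alpha}(\mathbb R^{d-1})}\le\varepsilon$. Suppose that on $D_j$ the functions $\mathcal A,\mathcal F,b$ agree with functions $\mathcal A_j,\mathcal F_j,b_j$ defined on $\mathbb R^d$. Let $\mathcal A_j$ take values in $\mathbb K_j$, with $\|\mathcal A_j\|_{C^{k,\alpha}}\le\Lambda$. Let $U=(Du,p)\in L^2(B_1)$ satisfy*

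$$\mathcal AU-\mathcal F=(\sigma,0),\qquad\operatorname{div}\sigma=b\quad\text{in }B_1.$$

*Then the restrictions of $u-u(0)$ and $p$ to $D_j\cap B_{\rho_k/2}$ extend to $C^{k+1,\alpha}(\mathbb R^d)$ and $C^{k,\alpha}(\mathbb R^d)$ respectively, with norms at most*

$$C\Big(\|U\|_*+\max_i\|\mathcal F_i\|_{C^{k,\alpha}}+\max_i\|b_i\|_{C^{k-1,\alpha}}\Big).$$

*Proof. Step 1: smooth separated interfaces.* In Steps 1 and 2 we assume that the $h_j$ are smooth, that $\inf(h_{j+1}-h_j)>0$, and that all data are smooth up to the boundary of each layer.

Then $U$ is piecewise smooth in $B_1$, by the classical argument. Near any point there is at most one interface. Flatten it by a shear; by (6.1) below, this changes $J$ by $O(\varepsilon)$. Absorb $b$ into $f$ by integrating in $x^d$. Difference quotients and Lemma 2.2(b) give all tangential derivatives in $L^2_{\rm loc}$. Then (2.4) gives all remaining derivatives on each side. We use this fact only qualitatively.

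*Step 2: the uniform estimate.* In this step derivatives are taken within the layers. Put

$$|\phi|_k=\max_j\sum_{l\le k}\|D^l\phi\|_{C^\alpha(D_j)},\qquad|\phi|_{-1}=\|\phi\|_\infty.$$

Define $|\phi|_{k;\rho}$ in the same way, using $D_j\cap B_\rho$. We prove by induction on $k$ that

$$|U|_{k;\rho_k}\le CN,\qquad N=\|U\|_*+|\mathcal F|_k+|b|_{k-1}. \tag{5.1}$$

For $k=0$, use the Newtonian potential to write $b=\operatorname{div}f_1$ in $B_1$, with $\|f_1\|_{C^\alpha(B_1)}\le C\|b\|_\infty$. Then (5.1) follows from Proposition 4.1 with $\omega(r)=r^\alpha$, after dividing by $CN$.

Let $k\ge1$. By induction, $|U|_{k-1;\rho_{k-1}}\le CN$. Normalize $u(0)=0$, and take $\psi\in C_c^\infty(B_{\rho_{k-1}})$ equal to $1$ on $B_{\rho_k}$. The pair $(\psi u,\psi p)$ has stress $\psi\sigma$ for the new data

$$\psi\mathcal F+\mathcal A(u\otimes\nabla\psi,0),\qquad\psi b+\sigma\nabla\psi.$$

So we may assume that the system holds in $\mathbb R^d$, that $u,p,\mathcal F,b$ are supported in $\operatorname{supp}\psi$, and that

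$$|U|_{k-1}+|\mathcal F|_k+|b|_{k-1}\le CN.$$

We must bound $X=|U|_k$, which is finite by Step 1.

Let $[\phi]_j(x')$ be the upper trace minus the lower trace of $\phi$ on the $j$th graph. Then $\|[\phi]_j\|_{C^{l,\alpha}}\le C|\phi|_l$ for $0\le l\le k$.

Fix $i<d$. Differentiating the transmission conditions $[u]_j=0$ and $[\sigma]_jn_j=0$ in $x^i$ gives

$$[\partial_iu]_j=-\partial_ih_j\,[\partial_du]_j,\qquad[\partial_i\sigma]_jn_j=-\partial_ih_j\,[\partial_d\sigma]_jn_j-[\sigma]_j\,\partial_in_j. \tag{5.2}$$

Define the following functions of $x'$:

$$z_j=\partial_ih_j\,[\partial_du]_j,\qquad q_j=[\partial_i\sigma-b\otimes e_i]_j\,n_j=[\partial_i\sigma]_jn_j+\partial_ih_j\,[b]_j.$$

By (5.2), every term contains a derivative of $h_j$ as a factor. Hence

$$\|z_j\|_{C^{k,\alpha}}+\|q_j\|_{C^{k-1,\alpha}}\le C\varepsilon(X+N). \tag{5.3}$$

Now put

$$w=\partial_iu+\sum_j\chi_jz_j,\qquad\sigma'=\partial_i\sigma-b\otimes e_i-\sum_j\chi_j\,q_j\otimes e_d.$$

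By (5.2), $w$ is continuous across every graph. The matrix $\sigma'$ is divergence free in each layer, and $[\sigma']_jn_j=0$. So $\operatorname{div}\sigma'=0$ in distributions.

Let $Y=(\sum_j\chi_jDz_j,0)$. Then $W=(Dw,\partial_ip)=\partial_iU+Y$ satisfies $\mathcal AW-\mathcal F'=(\sigma',0)$, where

$$\mathcal F'=\partial_i\mathcal F-(\partial_i\mathcal A)U+\mathcal AY+\Big(b\otimes e_i+\sum_j\chi_j\,q_j\otimes e_d,\ 0\Big).$$

By (5.3), $|Y|_{k-1}+|\mathcal F'|_{k-1}\le CN+C\varepsilon X$. Integration by parts in each layer gives $\|\partial_iU\|_*\le C\|U\|_\infty$. Therefore $\|W\|_*\le CN+C\varepsilon X$.

Apply (5.1) of order $k-1$ to $W$. Since $\partial_iU$ is supported in a fixed compact subset of $B_{\rho_{k-1}}$, we obtain

$$|\partial_iU|_{k-1}\le CN+C\varepsilon X\qquad(i<d).$$

By (2.4),

$$|\partial_dU|_{k-1}\le CN+C\sum_{i<d}|\partial_iU|_{k-1}.$$

Thus $X\le CN+C\varepsilon X$, with $C$ independent of $\varepsilon$ and of the gaps between the graphs. Taking $\varepsilon$ small proves (5.1).

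*Step 3: general interfaces.* Replace $h_j$ by $h_j*\zeta_t+(j-j_*)t$, and mollify $\mathcal A_j,\mathcal F_j,b_j$ at scale $t$. The hypotheses are preserved, and Steps 1 and 2 apply.

After writing the body forces as $x^d$-derivatives, Lemma 2.2(c) gives solutions $U^t\to U$ in $L^2(B_1)$. They satisfy (5.1) uniformly in $t$.

Any two points $x,y$ of an approximating layer can be joined within it by a curve of length at most $C|x-y|$. To see this, take the segment and truncate its last coordinate to lie slightly inside the two bounding graphs.

For open sets with this property, Whitney's theorem [W; St, Ch. VI] extends any function whose derivatives up to order $l$ are in $C^\alpha$ to $C^{l,\alpha}(\mathbb R^d)$. The bound depends only on $d$, $l$, $\alpha$ and the constant $C$ above.

Apply this to $\psi(u^t-u^t(0))$ and $\psi p^t$, where $\psi\in C_c^\infty(B_{\rho_k})$ equals $1$ on $B_{\rho_k/2}$. Each compact subset of $D_j$ lies in the $j$th approximating layer for small $t$. The Arzelà–Ascoli theorem now gives the required extensions. ∎

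## 6. Proofs of Theorems A and B

**Reduction to ordered graphs.** By the remark after (4.3), all the boundaries involved are uniformly $C^1$. In the global case we include $\Omega$ among the sets $\Omega_i$. Fix $\varepsilon>0$ and a point $x_0$. For small $\rho$, consider the boundaries that meet $B_\rho(x_0)$.

Call $\Omega_i$ and its exterior the two *sides* of $\partial\Omega_i$. Since the sets are nested or disjoint, for any two boundaries some side of the first is disjoint from some side of the second.

At each boundary point, each side contains a cone around its inner normal, with half-angle $\pi/2-\varepsilon/4$ and height depending only on $\varepsilon$ and the given constants. If $\rho$ is small, two such cones with vertices in $B_\rho(x_0)$ can be disjoint only if their axes are opposite up to an angle $\varepsilon$.

So, after a rotation, all these boundaries are graphs of slope $O(\varepsilon)$ in a cylinder of size $4\rho$ around $x_0$. Two upper sides always meet, and so do two lower sides. Hence, for each pair of graphs, the upper side of one is disjoint from the lower side of the other. The graphs are therefore ordered.

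The nonempty intersections of the phases with $B_\rho(x_0)$ are exactly those of the layers lying in $\Omega$. If no boundary meets the ball, we insert an artificial flat interface outside it.

Condition (1.3) persists in the new coordinates, with a larger $K$. Indeed, it says that in each small ball of radius $r$ the boundary lies within $Cr\omega(r)$ of a hyperplane. For a graph of small slope and small $r$, this hyperplane has slope at most $1$.

Rescale $B_\rho(x_0)$ to $B_1$. Extend the graph functions to $\mathbb R^{d-1}$ by composing them with a fixed smooth compactly supported map into $B_2'$ that is the identity on $B'_1$. This preserves their order.

In the setting of Theorem A, the rescaled graphs satisfy $\|\nabla h_j\|_{C^{k,\alpha}}\le C(\varepsilon+\rho^\alpha)$. Treat the extensions of $A$ from the phases meeting the ball in the same way, using a map of $\mathbb R^d$ into $B_2$. They stay within $C\rho^\alpha$ of a value of $A$, so they satisfy (1.2) with $\nu/2$. Their norms are bounded independently of $\rho\le1$. On layers that miss the ball, use a constant coefficient.

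**The interior case.** Choose $\varepsilon$ small and then $\rho$ small. Proposition 4.1, after normalization, gives Theorem B in a ball of fixed radius around each $x_0\in\Omega'$. For distant points, (1.4) follows from the $L^\infty$ bound.

For Theorem A, write $b$ locally as the divergence of a $C^\alpha$ matrix. Proposition 4.1 then shows that $U$ is locally bounded, so Proposition 5.1 applies. A partition of unity joins the local extensions.

**The global case.** Let $x_0\in\partial\Omega$. After rescaling, $\Omega$ is locally $\{x^d>h_\partial(x')\}$ with $h_\partial(0)=0$, and all other graphs lie above $h_\partial$.

Apply the volume preserving shear $\Phi(x)=(x',x^d-h_\partial(x'))$, transporting $u,p,g,b$ by composition. The system takes the form of Section 2, with

$$J=D\Phi^T,\qquad A_{\rm new}G=\big(A(GJ^T)\big)J,\qquad f_{\rm new}=fJ. \tag{6.1}$$

(If the matrix $J$ is not initially the identity, it is multiplied on the right by $D\Phi^T$.) For small $\varepsilon$ the new coefficient lies in $\mathbb K_+$, after decreasing $\nu$ by a fixed factor. The system holds in a half-ball, and $u=0$ on its flat face.

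Let $\bar x=(x',-x^d)$. For $x^d<0$ define

$$u(x)=-u(\bar x),\quad p(x)=p(\bar x),\quad\sigma(x)=\sigma(\bar x)J_-,\quad b(x)=-b(\bar x).$$

Then $u\in W^{1,1}$ in the full ball, and $Du(x)=Du(\bar x)J_-$ for $x^d<0$. In the lower half, the relation $\mathcal AU-\mathcal F=(\sigma,0)$ holds with $A,J,f,g$ replaced by

$$G\mapsto\big(A(GJ_-)\big)J_-,\qquad JJ_-,\qquad fJ_-,\qquad g,$$

all evaluated at $\bar x$. This coefficient lies in $\mathbb K_-$.

For a test function $\phi$, the function $\phi_1(x)=\phi(x)-\phi(\bar x)$ vanishes on $\{x^d=0\}$. It is therefore a limit of test functions supported in the upper half-ball whose gradients converge boundedly and a.e. Hence

$$\int\sigma:D\phi=\int_{x^d>0}\sigma:D\phi_1=-\int_{x^d>0}b\cdot\phi_1=-\int b\cdot\phi .$$

So the reflected pair solves the system in the full ball.

The interfaces are now $0$ and $\pm(h_j-h_\partial)$. They form a layering with $m\le2M+1$ and $h_{j_*}=0$. Condition (1.3) and the Hölder bounds are preserved under differences.

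The matrix $J$ is $C^{k,\alpha}$ in Theorem A, and has modulus of continuity $C\omega$ in Theorem B. The shear is bi-Lipschitz, and each layer lies on one side of the reflection plane. Thus the piecewise norms of the new coefficients and data are controlled by the original ones.

After a further fixed dilation, Propositions 4.1 and 5.1 apply as before. They give both theorems in a neighbourhood of $\partial\Omega$ of fixed width. The interior case covers the rest of $\Omega$. ∎

## 7. Sharpness

Each example below is local and has a single interface, which can be closed up away from the origin.

**The exponent in Theorem A is optimal.** Let $h(x')=|x^1|^{k+1+\alpha}$. Take $A=\mathrm{Id}$, $g=0$, $b=0$ and $f=\chi_{\{x^d>h\}}\,e_1\otimes e_d$. Let $(u,p)$ be any solution near $0$.

At the origin the transmission conditions read

$$[Du]=c\otimes e_d,\qquad c\cdot e_d=0,\qquad c+[p]e_d=e_1.$$

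So $c=e_1$. Since $[u]=0$, it follows that near $0$

$$\partial_1h=-[\partial_1u^1]\big/[\partial_du^1].$$

If $Du$ were piecewise $C^{k,\alpha'}$ for some $\alpha'\in(\alpha,1)$, then $\partial_1h$ would be $C^{k,\alpha'}$. This is false.

**Condition (1.3) is strictly weaker than $C^{1,\mathrm{Dini}}$.** Every $C^{1,\omega}$ graph satisfies (1.3), by Taylor's formula. Now let $h(t)=t/\log(1/|t|)$ near $t=0$. For small $r$,

$$\Big|h(t)-\frac t{\log(1/r)}\Big|\le\frac{Cr}{\log^2(1/r)}\quad(|t|\le3r),\qquad|h''(t)|\le\frac C{|t|\log^2(1/|t|)}.$$

Use the first bound on intervals of radius $r$ centred within $2r$ of the origin, and the second on the others. This gives (1.3) with the Dini function $\log^{-2}(1/r)$. However, $h'(t)-h'(0)\sim1/\log(1/|t|)$, so $h'$ is not Dini continuous. Theorem B applies to this interface, while the results of [CDX, DX1] do not.

**The Dini condition in (1.3) cannot be relaxed.** Let $\omega_0:[0,1]\to[0,1]$ be any continuous, concave, increasing function with $\omega_0(0)=0$ and $\int_0^1\omega_0(t)\,dt/t=\infty$. In dimension $2$, put

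$$h(t)=\int_0^{|t|}\omega_0,\qquad O=\{x^2>h(x^1)\}.$$

Then $h$ satisfies (1.3) with $\omega_0$.

Let $v$ be the Newtonian potential with $\Delta v=\chi_{O\cap B_1}$. Then $u=\nabla v$ and $p=-\chi_O$ solve (1.1) in $B_1$, with $A=\mathrm{Id}$, $f=0$, $b=0$ and the piecewise constant function $g=\chi_O$.

In polar coordinates $(r,\varphi)$, the set $O\cap\partial B_r$ is an arc $\vartheta(r)<\varphi<\pi-\vartheta(r)$. Concavity gives $\omega_0(r)/4\le\tan\vartheta(r)\le1$. The kernel of $(\partial_1^2-\partial_2^2)\Delta^{-1}$ is $-\cos2\varphi/(\pi r^2)$. Averaging this kernel over discs of radius $s$ leaves it unchanged outside $B_s$ and makes it zero inside. Therefore

$$(\partial_1u^1-\partial_2u^2)_{B_s}=\frac1\pi\int_s^1\frac{\sin2\vartheta(r)}r\,dr\longrightarrow\infty\qquad(s\to0).$$

So $Du$ is unbounded.
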